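\documentclass[fleqn,a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\T{\mathbb T}
\def\eps{\varepsilon}
\def\ph{\varphi}
\def\cX{\mathcal X}
\def\cK{\mathcal K}
\def\cS{\mathcal S}
\def\cG{\mathcal G}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\Cov{\mathrm{Cov}}
\def\dv{\mathrm{div}}

\title{The Schr\"odinger equation with spatial white noise potential\\ in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Schr\"odinger equation with a weakly coupled white noise potential in dimension $4$. For every coupling below the conjectured critical value, we identify the limit of the solutions and prove that the resolvent has Gaussian fluctuations. The renormalized operator ceases to be bounded from below at a strictly smaller coupling, which we compute. The proofs rely on a change of unknown and on the Sobolev inequality, and use no perturbative expansion.
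\end{abstract}

\noindent {\bf 2020 Mathematics Subject Classification}: 60H25, 60H17, 35Q41, 35B27.\medskip

\noindent {\bf Key words}: Schr\"odinger equation, white noise, Anderson Hamiltonian, critical dimension.

\section{Introduction}

This article deals with the Schr\"odinger equation on the torus of dimension $4$, with a potential given by a spatial white noise. This dimension is critical: the noise has the same scaling as the Laplacian, so that it is not a small perturbation at small scales.

Let $\xi_\eps$ be the white noise regularized at scale $\eps$ and $c_\eps$ a renormalization constant. The equation for the unknown $\psi$ is:
\begin{equation}\label{e1.1}
i\frac{d\psi}{dt}=H_\eps\psi,\qquad H_\eps=-\Delta+\lambda\xi_\eps+c_\eps,\qquad x\in\T^4=\R^4/\Z^4 .
\end{equation}
In dimension $2$, Debussche and Weber \cite{DW} took the limit $\eps\to0$ with $\lambda$ fixed, in the linear and in the cubic equation, by means of the exponential transform of \cite{HL}. The operator has since been constructed in dimension $3$ (\cite{GUZ}, \cite{Labbe}, \cite{MO}), and the nonlinear theory has been widely extended (see for instance \cite{TV}, \cite{MZ}). All these works use that only finitely many terms of the expansion in powers of the noise are singular. In dimension $4$ this is false. As for other marginal problems \cite{CSZ}, the natural regime is then
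$$
\lambda=\frac{g}{\sqrt{|\ln\eps|}},\qquad g>0 \mbox{ fixed}.
$$
Gabriel and Rosati \cite{GR} analysed the renormalized expansion of the Green function in this regime. They found, at the perturbative level, Gaussian fluctuations whose variance is finite up to a critical coupling, equal to $\sqrt2\,\pi$ with our normalization. Deng and Shen \cite{DS} proved the Gaussian limit for the Green function itself when $g$ is small enough. To our knowledge the rest of the range was open.

We treat the whole range $0<g<\sqrt2\,\pi$. Set
$$
\bar\sigma=\frac{g^2}{2\pi^2}\in(0,1),\qquad \Theta=(1-\bar\sigma)^{-1/4},\qquad G_0(z)=(-\Delta-\Theta z)^{-1}.
$$
For a suitable $c_\eps$, the resolvent $(H_\eps-z)^{-1}$ converges weakly to $G_0(z)$. Its fluctuations are of order $\lambda$ and have the law of $(1-\bar\sigma)^{-1/2}G_0\,\eta\,G_0$, where $\eta$ is a white noise (Theorem \ref{t5.3}). The solutions of \eqref{e1.1} with prepared data behave as $u_\eps\, e^{it\Delta/\Theta}v_0$, where $u_\eps$ is an oscillating field with a lognormal limit law (Theorem \ref{t5.4}). Thus the noise slows down the free evolution by the factor $\Theta$.

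A second transition takes place inside this range (Theorem \ref{t5.5}). For $g<2\pi/\sqrt3$, the eigenvalues of $H_\eps$ converge to those of $-\Delta/\Theta$. For $g>2\pi/\sqrt3$, the bottom of the spectrum goes to $-\infty$ like $-\eps^{-2}$. Between $2\pi/\sqrt3$ and $\sqrt2\,\pi$ the Gaussian limit therefore holds although the noise creates very deep bound states, which a power series cannot see.

The proof has three steps. We first add to the potential a nonnegative function $W$, obtained by a convex projection, which enforces a Sobolev inequality for the operator. This inequality and Gaussian concentration control a change of unknown $\psi=uv$ at every scale, and we compute how the moments of $u$ depend on the scale. We then show that $W$ is made of rare bumps. A bump of size $r$ sits at a given place with probability at most $\eps^{\beta'}r^{8/3}$, and $\beta'$ can be taken positive precisely when $g<\sqrt2\,\pi$. Finally, we remove $W$ by spectral averaging.

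Several ideas are borrowed. The function $u$ plays the role of the exponential in \cite{HL}, \cite{DW} and is a landscape function in the sense of \cite{FM}. The use of the Gaussian spectral gap follows stochastic homogenization \cite{GO}. That the cost of a bound state is given by an optimal Sobolev type constant is known from the physics literature \cite{Cardy} and, in dimension $2$, from \cite{CvZ}. We also use F\"ollmer's drift \cite{Lehec}, concentration compactness \cite{Lions}, and weak $L^1$ bounds for resolvents as in \cite{AM}.

Our constant $c_\eps$ is defined by an implicit condition and not by Feynman diagrams. The fluctuations are centered at a deterministic Fourier multiplier, which converges to $G_0$ at a rate that we do not estimate. We do not treat $g\ge\sqrt2\,\pi$, nor the nonlinear equation.
\medskip

We write $\|\cdot\|_p$ for the norm of $L^p$ in space and $[F]_q=(\E|F|^q)^{1/q}$. Bounds on $[\,\cdot\,]_q$ are meant for every finite $q$. The letter $c$ stands for positive constants independent of $\eps$, and $\eps$ is always small enough. An event is overwhelming if its probability is at least $1-\eps^{20}$. We write $\eps^{-o(1)}$ for a deterministic quantity which is $O(\eps^{-a})$ for all $a>0$.

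\section{Preliminaries}\label{s2}

Let $\rho\ge0$ be an even Schwartz function on $\R^4$, with integral $1$ and compactly supported Fourier transform. Set $\rho_\eps=\eps^{-4}\rho(\cdot/\eps)$ and $\xi_\eps=\rho_\eps*\xi$, where $\xi$ is a real white noise on $\T^4$. Only finitely many Fourier modes are involved. We therefore regard $\xi$ as a standard Gaussian vector in the space $\cX\subset L^2(\T^4)$ spanned by these modes. The norm of $\cX$ is $|\cdot|$ and $D$ is the gradient on $\cX$.

For locally Lipschitz functions on $\cX$ we use the classical formulas (see \cite{Pisier}, \cite{NP}):
\begin{gather}
[F-\E F]_q\le c\,[DF]_q,\qquad \E e^{F-\E F}\le \E e^{2|DF|^2},\label{e2.1}\\
\Cov(F,F')=\int_0^1\E\langle DF(\xi),DF'(\xi_\tau)\rangle\,d\tau .\label{e2.2}
\end{gather}
Here $\xi_\tau$ is a copy of $\xi$ which has correlation $\tau$ with it. Also, a $1$-Lipschitz function exceeds its mean, or its median, by $t$ with probability at most $e^{-t^2/2}$.

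Let $S=8\pi/\sqrt6$ be the best constant in the inequality $S\|\ph\|_4^2\le\|\nabla\ph\|_2^2$ on $\R^4$. Until the end of Theorem \ref{t5.4} we assume $\bar\sigma<1$. We set $\beta=\frac83(1/\bar\sigma-1)$ and fix $\beta'\in(0,\beta)$. If $\bar\sigma<2/3$, then $\beta>4/3$ and we take $\beta'>4/3$. The number $s>0$ is small and depends only on $g$ and $\beta'$; the main condition on it is \eqref{e4.1}. Finally:
$$
\gamma=\min\Big(\frac{\beta'}2,\frac{s^2}{20g^2}\Big),\qquad M=4\Theta .
$$

We now modify the potential. For $\mu\ge0$, the function
$$
\cS(\eta)=\inf\Big\{\int_{\T^4}|\nabla\ph|^2+(\mu+\lambda\rho_\eps*\eta)\ph^2\;:\;\|\ph\|_4=1\Big\}
$$
is concave on $\cX$. Let $\Pi$ be the nearest point projection on the convex set $\cK=\{\cS\ge s\}$. The maps $\Pi$ and $1-\Pi$ are $1$-Lipschitz and commute with translations. The derivative $\Pi'$ exists almost everywhere, is symmetric and satisfies $0\le\Pi'\le1$. Define
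$$
W=\lambda\rho_\eps*(\Pi\xi-\xi),\qquad V=\mu+\lambda\xi_\eps+W,\qquad H=-\Delta+V .
$$
These fields are stationary and, for every realization of the noise,
\begin{equation}\label{e2.3}
\langle\ph,H\ph\rangle\ge s\|\ph\|_4^2 .
\end{equation}
We call {\it defect} a function $\ph>0$ such that $\|\ph\|_4=1$ and $H\ph=s\ph^3$.

\begin{Lemma}\label{l2.1}
We have $W=\rho_\eps*\rho_\eps*W_0$, where $W_0=\sum\kappa_\ph\ph^2$ is a finite sum over defects, with $\kappa_\ph\ge0$. In particular $W\ge0$.
\end{Lemma}
{\bf Proof:}
If $\xi\in\cK$ then $W=0$. Otherwise $\cS(\Pi\xi)=s<S$. Below the level $S$, minimizing sequences are compact in $H^1$ (\cite{Aubin}, \cite{Lions}), and the minimizers are the defects, up to a sign. Since $\cS$ is an infimum of affine functions, its superdifferential at $\Pi\xi$ is the convex hull of the vectors $\lambda\rho_\eps*\ph^2$, where $\ph$ is a defect. Moreover $\cS>s$ on large constants. The result is then the Lagrange multiplier rule.
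\hfill$\square$
\medskip

For $\nu>0$ we set
$$
G=(H+\nu)^{-1},\qquad w=G1>0,\qquad m^2=\frac1{\E w},\qquad u=m^2w .
$$
The change of unknown is based on the identity
\begin{equation}\label{e2.4}
u\,(H+\nu)(uF)=-\dv(u^2\nabla F)+m^2uF .
\end{equation}
By the spectral theorem, $\nu/m^2=\E\langle1,\nu G1\rangle$ increases strictly from $0$ to $1$ with $\nu$. By \eqref{e2.3}, $m^2\ge\nu+s$. Hence there is a unique $\nu_*$ at which $m^2=M\nu_*$, it satisfies $\nu_*\ge s/M$, and
$$
\nu\le m^2\le M\nu\quad\mbox{for }\nu\ge\nu_* .
$$
We also record that
\begin{equation}\label{e2.5}
\frac{dm^2}{d\nu}=\E u^2,\qquad \nu\,\E u^2\le m^2 ,
\end{equation}
the inequality being a consequence of $\nu G^2\le G$.

\begin{Lemma}\label{l2.2}
There exists $\mu\in(0,c\,\eps^{-2}]$ such that
\begin{equation}\label{e2.6}
\E W=\eps^\gamma\nu_* .
\end{equation}
For this value, $\nu_*\le c\,\eps^{-2}$, $[\,\|V\|_\infty]_q\le c\,\eps^{-2}$, and $\|V\|_\infty\le c\,\eps^{-2}$ with overwhelming probability.
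\end{Lemma}
{\bf Proof:}
Changing $\mu$ translates $\cK$, so both sides of \eqref{e2.6} are continuous in $\mu$. Jensen's inequality gives $m^2\le\nu+\mu+\E W$, that is
$$
(M-1)\nu_*\le\mu+\E W .
$$
At $\mu=0$ the left hand side of \eqref{e2.6} is thus the larger one. Take now $\mu=A\eps^{-2}$ with $A$ large. Then $\cK$ contains $0$, and it contains $\xi$ with overwhelming probability, because $\xi_\eps(x)$ has variance $c\,\eps^{-4}$. Hence $\E W\le\eps$ and the right hand side is the larger one. This gives $\mu$, and the bound on $\nu_*$ follows from the displayed inequality. Finally $V(x)$ is $c\lambda\eps^{-2}$-Lipschitz in $\xi$, with mean $O(\eps^{-2})$, and $V$ is a trigonometric polynomial of degree $O(1/\eps)$. We conclude by concentration and a union bound.
\hfill$\square$
\medskip

From now on $\mu$ has this value. We will see in Section \ref{s4} that $\nu_*$ is bounded. For the moment we work with
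$$
\nu\in I=[\nu_*,\nu_0],\qquad \nu_0=\lambda^{-1}\eps^{-2}.
$$

The next estimate, in the spirit of \cite{Stampacchia}, is the reason why \eqref{e2.3} is enough to control $u$.

\begin{Lemma}\label{l2.3}
Let $V$ be any bounded potential on $\T^4$ such that $-\Delta+V\ge\frac s{10}\|\cdot\|_4^2$, and let $w=(-\Delta+V+\nu)^{-1}1$. For $T\ge2$, the derivative of $\ln w(x)$ with respect to $V$ in the direction $h$ is bounded by
$$
c\,(\ln T)^{1/2}\|h\|_2+c\,(\|V_+\|_\infty+\nu)\,T^{-1/2}\|h\|_4 .
$$
\end{Lemma}
{\bf Proof:}
Let $f(y)=G(x,y)/(w(x)w(y))$, where $G$ is the Green function on the torus. The derivative equals $-\int fw^2h$. We have $-\dv(w^2\nabla f)+wf=\delta_x$. Testing this equation against $f_t=\min(f,t)$, we obtain
$$
\frac s{10}\|wf_t\|_4^2\le\int w^2|\nabla f_t|^2+wf_t^2\le t,\qquad\mbox{hence}\qquad \int_{f>t}w^4\le c\,t^{-2}.
$$
Since also $\|w\|_4\le c$, it follows that
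$$
\int_{f\le T}f^2w^4\le c\ln T,\qquad \|fw^21_{f>T}\|_{4/3}\le c\,\|1/w\|_\infty T^{-1/2}.
$$
The maximum principle gives $1/w\le\|V_+\|_\infty+\nu$, and H\"older's inequality ends the proof.
\hfill$\square$
\medskip

We need the following form of Moser's estimate. If $F\ge0$ and $-\dv(a\nabla F)\le r^{-2}aF$ in a ball $B_{2r}$, then
\begin{equation}\label{e2.7}
\sup_{B_r}F\le c\Big(\frac1{r^4}\int_{B_{2r}}a^8\cdot\frac1{r^4}\int_{B_{2r}}a^{-8}\Big)^{c}\;\frac1{r^4}\int_{B_{2r}}F .
\end{equation}
This is \cite{BS}, Theorem 1.1, applied to the subsolution $F(x)e^{t/r}$ in five variables.

Below, $G(x,y)$ is the Green function of the periodic operator on $\R^4$; its periodization is the Green function on the torus. We write $K(y)=|y|^{-2}e^{-c\,m|y|}$, where the rate $c$ may decrease from line to line.

\begin{Lemma}\label{l2.4}
Uniformly in $\nu\in I$, we have $[u]_q+[1/u]_q\le c$ and $[G(x,y)]_q\le cK(x-y)$.
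\end{Lemma}
{\bf Proof:}
Apply Lemma \ref{l2.3} to $h=\lambda\rho_\eps*\eta$ with $|\eta|\le1$, so that $\|h\|_2\le\lambda$ and $\|h\|_4\le c/\eps$. We get
\begin{equation}\label{e2.8}
|D\ln w(x)|^2\le c\lambda^2\ln\big(2+(\|V\|_\infty+\nu)/\eps\big).
\end{equation}
Since $\lambda^2|\ln\eps|$ is constant, Lemma \ref{l2.2} shows that all exponential moments of the right hand side are bounded. The first claim follows from \eqref{e2.1}.

On $\R^4$ we have $H\ge0$, because the periodic ground state is positive. A partition of unity $\sum\chi_j^2=1$ at unit scale and \eqref{e2.3} give $H+c\ge s\|\cdot\|_4^2$. Therefore $H+\nu/2\ge c\|\cdot\|_4^2$ on $\R^4$. Conjugating by $e^\phi$ with $|\nabla\phi|^2\le\nu/2$, we deduce for any two balls:
$$
\|1_BG1_{B'}\|_{L^{4/3}\to L^4}\le c\,e^{-c\,m\,\mathrm{dist}(B,B')}.
$$
By \eqref{e2.4}, the function
$$
\cG(x,y)=\frac{G(x,y)}{u(x)u(y)}
$$
is a subsolution for $a=u^2$ in each variable, off the diagonal. We apply \eqref{e2.7} in both variables, on balls $B,B'$ around $x,y$ of radius $r=\min(|x-y|/10,1/m)$. The mean of $\cG$ on $B\times B'$ is at most $c\,r^{-8}e^{-c\,m|x-y|}\|1_B/u\|_{4/3}\|1_{B'}/u\|_{4/3}$. The second claim follows from the first.
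\hfill$\square$
\medskip

It is often convenient to take $1/m$ as the unit of length, so that potentials are divided by $m^2$ and $w=u$. We call this the {\it rescaled frame}. In dimension $4$ it preserves $\lambda$ and the $L^2$ norm of potentials. The period becomes $m$, the regularization scale becomes $\eps m$, and $\E W\le\eps^\gamma$.

If a function $F$ of the potential has functional derivative $\delta F/\delta V(y)=j(y)$, $y\in\R^4$, then
$$
DF=\lambda\,\Pi'\,\bar j,\qquad\mbox{where } \bar j\in\cX \mbox{ is the periodization of }\rho_\eps*j .
$$
The basic examples are
$$
\frac{\delta G(x,x')}{\delta V(y)}=-G(x,y)G(y,x'),\qquad \frac{\delta\ln u(x)}{\delta V(y)}=-k(x,y),\qquad k(x,y)=\cG(x,y)u(y)^2 .
$$
In the rescaled frame $|\bar K|\le c/\lambda$. Since $K(x-y)K(y-x')$ is bounded by $cK(x-x')(K(x-y)+K(y-x'))$, we deduce
\begin{equation}\label{e2.9}
[Du(x)]_q\le c,\qquad [DG(x,x')]_q\le cK(x-x').
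\end{equation}
We now check that the factor $\Pi'$ can be ignored.

\begin{Lemma}\label{l2.5}
In the rescaled frame, there is $p>1$ such that $[W(x)]_p\le c\,\eps^{\gamma/2}$. If $j$ is a random function with $[j(y)]_q+[Dj(y)]_q\le cK(y)$, then
$$
\E|(1-\Pi')\bar j|^2\le c\,\eps^{\gamma/5}.
$$
\end{Lemma}
{\bf Proof:}
The first bound follows by interpolation between $\E W\le\eps^\gamma$ and $[W(x)]_2\le c\,\eps^{-2}$. Write $\xi=\sqrt{1-\delta^2}\,\xi'+\delta\xi''$, with independent copies $\xi',\xi''$ and $\delta=\eps^{\gamma/8}$, and set $j'=\E(j|\xi')$. The Poincar\'e inequality in $\xi''$ gives $\E|\bar j-\bar j'|^2\le c\,\delta^2\lambda^{-2}$. Next, since $0\le1-\Pi'\le1$, an integration by parts in $\xi''$ gives
$$
\E|(1-\Pi')\bar j'|^2\le\E\langle\bar j',(1-\Pi')\bar j'\rangle=-\frac1{\delta\lambda}\E\Big(\langle\xi'',\bar j'\rangle\int j'W\Big)\le c\,\delta^{-1}\lambda^{-2}\eps^{\gamma/2}.
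$$
We used H\"older's inequality and $K\in L^1$ in the last step.
\hfill$\square$

\section{The modified equation}\label{s3}

The aim of this section is to describe $G$ and the moments of $u$ for all $\nu\in I$. We consider an arbitrary sequence $\eps\to0$, $\nu\in I$, and extract subsequences freely; this yields statements which are uniform in $\nu$. We work in the rescaled frame unless otherwise stated. By Lemma \ref{l2.4}, we may assume that $\E G(0,\cdot)$ converges weakly in $L^{3/2}$ to an even function $\Gamma\le cK$, with $\int\Gamma=1$.

We denote by $u_\theta$ the field built from $\xi_\theta$ and set
$$
N(\theta)=\E(u^2u_\theta^2),\qquad \cC(\theta)=\int_0^\theta N(\tau)\,d\tau .
$$

\begin{Lemma}\label{l3.1}
(i) If $F=u^au_\theta^b$ with $a,b\in\R$, and $f\in L^1(\R^4)$, then $[\int f(F-\E F)]_q\to0$.

\noindent (ii) $[\cG(0,y)-\Gamma(y)]_q$ is bounded by $cK(y)$ and tends to $0$ in Lebesgue measure.

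\noindent (iii) If $\eps m\to0$, then $[u(y)-u(0)]_q\to0$ uniformly for $|y|\le c\,\eps m$.
\end{Lemma}
{\bf Proof:}
(i) By density we may take $f$ bounded with compact support. The functional derivatives of $\int fF$ are then bounded in $[\,\cdot\,]_q$ by $c\,|f|*K$, which is bounded and decays exponentially. By \eqref{e2.1}, the fluctuation is $O(\lambda)$.

(ii) Let $Q,Q'$ be cubes at positive distance. By \eqref{e2.4}, Caccioppoli's inequality and Lemma \ref{l2.4}, we have $\E\int_{Q\times Q'}|\nabla\cG|^{3/2}\le c$. Cut $Q\times Q'$ into cubes of side $\delta$. By the Poincar\'e inequality, $\cG$ is within $O(\delta)$, in the norm $\E\int|\cdot|$, of its average on each small cube with respect to the weight $u(x)u(y)$. This average is the mean of $G$ divided by the mean of $u(x)u(y)$. As $\eps\to0$, the denominator tends to $1$ by (i). The numerator tends to the mean of $\Gamma(x-y)$, by the argument used for (i). Letting $\delta\to0$, we get $\E\int_{Q\times Q'}|\cG(x,y)-\Gamma(x-y)|\to0$. We conclude by stationarity and Lemma \ref{l2.4}.

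(iii) Multiply the equation for $u$ by $u$ and take the expectation. As $\mu,\nu,W\ge0$, this gives $\E|\nabla u|^2\le1+c\lambda(\eps m)^{-2}$, and the claim follows.
\hfill$\square$
\medskip

To differentiate in $\nu$, we introduce the stationary fields
$$
Y=\frac{Gu}{u},\qquad w_p(x)=\int G(x,y)e^{ip\cdot(y-x)}dy,\qquad v_p=\frac{w_p}{w},\qquad Z_p=\frac{v_p}{\E v_p}.
$$
Here $p\in\C^4$ and $|p|\le p_0$. The constant $p_0$ is small enough for the integrals to converge and for $|\E v_p-1|\le1/2$ to hold. By Lemma \ref{l3.1}, in every norm $[\,\cdot\,]_q$:
\begin{equation}\label{e3.1}
Y-\E u^2\to0,\qquad v_p-\hat\Gamma(p)\to0 .
\end{equation}
We associate with $Y$ the function $J=(\E u^2)\,\Gamma*\Gamma$, and with $Z_p$ the function $J_p(y)=\Gamma(y)(e^{ip\cdot y}-1)$.

\begin{Lemma}\label{l3.2}
Let $(Z,J)$ be one of these pairs and $a,b\in\R$. Then $[Z-\E Z]_q\le c\lambda$ and, all fields being evaluated at $0$,
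\begin{align*}
&\Cov(u^au_\theta^b,Z)=\lambda^2\,\E(u^au_\theta^b)\,\big(a\,\cC(1)+b\,\cC(\theta)\big)\int\Gamma J+R,\\
&\E\big(u^2(Z_p-1)(Z_{-p}-1)\big)=\lambda^2\,\E u^2\;\cC(1)\int J_pJ_{-p}+R .
\end{align*}
The remainders $R$ are $O(\lambda^2)$. They are $o(\lambda^2)$ if $m\to\infty$ and $\eps m\to0$.
\end{Lemma}
{\bf Proof:}
We have $\delta Z(0)/\delta V(y)=-j(y)$, where $j$ is respectively
$$
k(0,y)\big(Y(y)-Y(0)\big)+\int k(0,x)k(x,y)dx,\qquad \frac{k(0,y)\big(e^{ip\cdot y}v_p(y)-v_p(0)\big)}{\E v_p}.
$$
By \eqref{e2.4}, the functions $F=Y$ and $F=e^{ip\cdot x}v_p$ solve $-\dv(u^2\nabla F)+uF=u^2$ and $ue^{ip\cdot x}$ respectively. Caccioppoli's inequality and stationarity give $[\nabla F(x)]_{3/2}\le c$ for $|x|\le1$. By interpolation, $[F(y)-F(0)]_q\le c|y|^\alpha$ near $0$, for some $\alpha>0$ depending on $q$. Consequently
$$
[j(y)]_q\le c\,|y|^\alpha K(y).
$$
The right hand side belongs to $L^2$, so that $[Z-\E Z]_q\le c\lambda$ by \eqref{e2.1}.

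Fix $q$ large. We can choose conjugate exponents $\ell<2<\ell'$ such that $K\in L^\ell$ and $|y|^\alpha K\in L^{\ell'}$. Let $k=k(0,\cdot)$ and let $j_\tau$ be built from $\xi_\tau$. Convolution with $\rho_\eps$ is a contraction in $L^\ell$ and $L^{\ell'}$, hence $\langle\bar k,\bar j_\tau\rangle$ is bounded in $[\,\cdot\,]_{q/2}$. By Lemma \ref{l3.1} and \eqref{e3.1}, $[k-\Gamma u^2]_q\to0$ in $L^\ell$ and $[j-Ju^2]_q\to0$ in $L^{\ell'}$. If $\eps m\to0$, Lemma \ref{l3.1}(iii) allows us to remove the convolutions. If $m\to\infty$, the periodization is negligible. By Lemma \ref{l3.1}(i), we then have
\begin{equation}\label{e3.2}
\langle\bar k,\bar j_\tau\rangle=\int\Gamma J\,u^2u_\tau^2+o(1)=N(\tau)\int\Gamma J+o(1).
\end{equation}

We apply \eqref{e2.2} to the pair of independent Gaussian vectors which defines $(\xi,\xi_\theta)$. The gradient of $u^au_\theta^b$ with respect to $\xi$ is $u^au_\theta^b(aD\ln u+b\theta D\ln u_\theta)$, and $\xi_\theta$ has correlation $\theta\tau$ with $\xi_\tau$. By \eqref{e2.9}, Lemma \ref{l2.5} applies to $k$ and $j$, so the factors $\Pi'$ can be dropped. The first formula follows from \eqref{e3.2}, since $\theta\int_0^1N(\theta\tau)d\tau=\cC(\theta)$.

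The second quantity is the covariance of $u^2(Z_p-1)$ and $Z_{-p}$, and we proceed in the same way. When the gradient falls on $u^2$, the factor $Z_p-1$ makes the contribution $O(\lambda^3)$. When it falls on $Z_p$, we use the analogue of \eqref{e3.2} for two functions $j$.
\hfill$\square$
\medskip

These covariances determine the dependence on the scale. In the original frame we set
$$
\sigma=\frac{\lambda^2}{2\pi^2}\ln\frac1{\eps m},\qquad\mbox{so that}\quad o(1)\le\sigma\le\bar\sigma+o(1)\quad\mbox{on } I .
$$

\begin{Proposition}\label{p3.3}
The function $\Gamma$ is the Green function of $1-\Delta$ on $\R^4$. Moreover, uniformly in $\nu\in I$ and for every $a\in\R$:
$$
\cC(1)=\frac1{1-\sigma}+o(1),\qquad \E u^a=(1-\sigma)^{-a(a-1)/8}+o(1).
$$
\end{Proposition}
{\bf Proof:}
We use the original frame. Below, $R$ denotes a remainder as in Lemma \ref{l3.2}. The interval $I$ has logarithmic length $O(\lambda^{-2})$, and its part outside $[1/\lambda,\lambda\eps^{-2}]$ has logarithmic length $O(|\ln\lambda|)$. Hence
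\begin{equation}\label{e3.3}
\int_I|R|\,\frac{d\nu}\nu\to0 .
\end{equation}
At $\nu=\nu_0$ we have $\|V\|_\infty\le c\lambda\nu_0$ with overwhelming probability. On this event a Neumann series gives $w_p=(1+O(\lambda))/(p\cdot p+\nu_0)$ for $|p|\le p_0m$. By Lemma \ref{l2.4}, the complementary event does not contribute to the moments. In particular all moments of $u$ tend to $1$ at $\nu_0$.

Let $A(p)=1/\E w_p$, which is even and holomorphic in $p$. As $\partial_\nu G=-G^2$, stationarity gives
$$
\partial_\nu A(p)=\Upsilon(p):=\frac{\E(w_pw_{-p})}{\E w_p\,\E w_{-p}}=\frac{\E(u^2Z_pZ_{-p})}{\E(uZ_p)\,\E(uZ_{-p})}.
$$
We expand this quotient with Lemma \ref{l3.2} and find, for $|p|\le p_0m$,
$$
\Upsilon(p)=\Upsilon(0)\Big(1+\lambda^2\cC(1)\int\big(\Gamma J_p+\Gamma J_{-p}+J_pJ_{-p}\big)\Big)+R .
$$
The integrand vanishes identically, because $(e-1)+(e^{-1}-1)+(e-1)(e^{-1}-1)=0$ for any $e\neq0$. Since $\Upsilon$ is even, Cauchy's estimates give $|\Upsilon(p)-\Upsilon(0)|\le|R|\,|p|^2/\nu$. In the same way $A(p)-A(0)=p\cdot p+O(\lambda|p|^2)$ at $\nu_0$. Integrating in $\nu$ and using \eqref{e3.3}, we obtain
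$$
A(p)=m^2+p\cdot p+o(|p|^2),\qquad |p|\le c\,m .
$$
Therefore $\hat\Gamma(p)=(1+p\cdot p)^{-1}$ near $0$, and for all real $p$ by analyticity.

It follows that, for the function $J$ associated with $Y$,
$$
\int\Gamma J=\E u^2\int_{\R^4}\frac{dp}{(2\pi)^4(1+|p|^2)^3}=\frac{\E u^2}{32\pi^2}.
$$
With $Y$ normalized as in the rescaled frame, $\partial_\nu\ln w=-Y/m^2$. Hence
$$
-m^2\partial_\nu\ln\E(u^au_\theta^b)=\frac{a\,\Cov(u^au_\theta^b,Y)+b\,\Cov(u^au_\theta^b,Y_\theta)}{\E(u^au_\theta^b)}-(a+b)\Cov(u,Y).
$$
By \eqref{e2.5}, $d\sigma=-\lambda^2\,\E u^2\,d\nu/(4\pi^2m^2)$. Lemma \ref{l3.2} and \eqref{e3.3} then yield
\begin{equation}\label{e3.4}
\partial_\sigma\ln\E(u^au_\theta^b)=\frac18\Big((a^2+b^2-a-b)\,\cC(1)+2ab\,\cC(\theta)\Big),
\end{equation}
up to an error which tends to $0$ in $L^1(d\sigma)$, uniformly in $\theta$. For $a=b=2$ this reads $\partial_\sigma N(\theta)=N(\theta)(\frac12\cC(1)+\cC(\theta))$. Since $N=\partial_\theta\cC$, an integration in $\theta$ gives, with an error of the same kind,
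$$
\partial_\sigma\cC(1)=\cC(1)^2 .
$$
The initial value is $1+o(1)$ and $\cC(1)$ is bounded above and below by Lemma \ref{l2.4}. Thus $1/\cC(1)=1-\sigma+o(1)$. The moments of $u$ are given by \eqref{e3.4} with $b=0$.
\hfill$\square$

\section{The defects}\label{s4}

We now show that defects are rare, and deduce that $\nu_*$ is bounded. Let $L$ be a large absolute constant, fixed in Proposition \ref{p4.3}, and $r_*=\nu_*^{-1/2}$. Given a constant $c_0>0$, let $\cB(r,x_0)\subset\cX$ be the event that there is a defect with
$$
\int_{B(x_0,3r)}\ph^2\ge c_0r^2 .
$$
We set $A=(S^2-g^2(\beta-\beta'))^{1/2}$ and require that
\begin{equation}\label{e4.1}
A+2s(1-\bar\sigma)^{-3/4}<S .
\end{equation}
We may assume that $\beta-\beta'$ is small enough for $A$ to be real.

\begin{Proposition}\label{p4.1}
Let $\bar r_\eps\to0$. For $\eps$ small and all $r$ with $c\,\eps\le r\le\min(\bar r_\eps,2Lr_*)$:
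$$
\P\big(\mathrm{dist}(\xi,\cB(r,x_0))\le s/\lambda\big)\le\eps^{\beta'}r^{8/3}.
$$
\end{Proposition}
{\bf Proof:}
Assume that this fails along a sequence, and call $P$ the probability. Take $\nu=\max(r^{-2},\nu_*)\in I$ and use the rescaled frame centered at $x_0$. Then $rm$ is of order $1$ and the period tends to infinity. We have
$$
\frac{S^2(1-\sigma)}{2\lambda^2}=\beta|\ln\eps|+\frac83|\ln r|+o(|\ln\eps|),
$$
so that, by Proposition \ref{p3.3},
\begin{equation}\label{e4.2}
2\lambda^2\cC(1)\ln(1/P)\le S^2-2g^2(\beta-\beta')+o(1).
\end{equation}

{\it A coupling.} By F\"ollmer's theorem (see \cite{Lehec}), there are a Brownian motion $(B_t)$ in $\cX$ and a drift $(b_t)$, adapted to the same filtration $(\cF_t)$, such that
$$
\mathrm{dist}\Big(B_1+\int_0^1b_t\,dt,\;\cB(r,x_0)\Big)\le\frac s\lambda,\qquad \E\int_0^1|b_t|^2dt=2\ln(1/P).
$$
In this proof $H$, $G$, $u$ and $W$ are built from $B_1$, which has the law of $\xi$. By \eqref{e4.2} and Markov's inequality,
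\begin{equation}\label{e4.3}
\lambda^2\cC(1)\int_0^1|b_t|^2dt\le A^2
\end{equation}
holds with a probability bounded from below.

Let $f\in C_c^\infty(\R^4)$ and $U_t=\E(u^2|\cF_t)$. The operator with kernel $u(x)^2f(x)k(x,y)$ has a fourth Schatten norm with bounded moments, because $K*K\in L^2$. We apply the Poincar\'e inequality, conditionally on $\cF_t$, to $\langle u^2f,\rho_\eps*b_t\rangle$ and obtain
$$
\lambda\,\E\int_0^1|\langle(u^2-U_t)f,\rho_\eps*b_t\rangle|\,dt\le c\lambda^2\Big(\E\int_0^1|b_t|^2dt\Big)^{1/2}\le c\lambda .
$$
Two copies of $B_1$ which are independent given $\cF_t$ have correlation $t$. Hence Lemma \ref{l3.1}(i) shows that $\|U_tf\|_2^2-N(t)\|f\|_2^2\to0$ in mean. On the event \eqref{e4.3}, the Cauchy-Schwarz inequality in $(t,x)$ therefore gives
\begin{equation}\label{e4.4}
\lambda\Big|\Big\langle u^2f,\rho_\eps*\int_0^1b_t\,dt\Big\rangle\Big|\le A\|f\|_2+o(1)
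\end{equation}
in probability. Also $\langle u^2f,W\rangle\to0$ in probability by Lemma \ref{l2.5}. Finally, by Lemma \ref{l3.1}, $Gf-u\,\Gamma*f\to0$ in $L^4_{loc}$ in probability, and $e^{c|x|}Gf$ is bounded in $L^4$ in probability.

{\it Passing to the limit.} For each $\eps$ we pick one outcome in the event \eqref{e4.3}. By a diagonal argument we can do so in such a way that, along a subsequence, the above convergences and bounds hold for a countable dense set of functions $f$. We can also ensure that $u$ and $1/u$ are bounded in every $L^q_{loc}$, and that $u$, $u^2$, $u^4$ converge weakly to the limits of their expectations.

Let $\eta\in\cB(r,x_0)$ be at distance at most $s/\lambda$ from $B_1+\int b_t\,dt$, and let $\ph$ be the corresponding defect. It solves
$$
(H+h)\ph=0,\qquad h=\lambda\rho_\eps*(\Pi\eta-\Pi B_1)-s\ph^2 .
$$
The potential $h$ is bounded in $L^2$ of a period, since $\Pi$ is Lipschitz. Along a subsequence, $u^2h$ converges weakly in $L^{q}_{loc}$, $q<2$, to some $h_0\in L^2(\R^4)$. By Lemma \ref{l2.1} applied to $\eta$,
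$$
h\ge\lambda\rho_\eps*\int_0^1b_t\,dt-W-h',\qquad \|h'\|_2\le2s .
$$
We test against $u^2f$ with $f\ge0$, and use \eqref{e4.4} and $\E u^4\le(1-\bar\sigma)^{-3/2}+o(1)$. By \eqref{e4.1}, the negative part of $h_0$ satisfies
$$
\|(h_0)_-\|_2\le A+2s(1-\bar\sigma)^{-3/4}<S .
$$

By \eqref{e2.4} and Caccioppoli's inequality, $u\nabla(\ph/u)$ is bounded in $L^2_{loc}$. Thus $\ph/u$ converges strongly in $L^3_{loc}$ to some $\Phi\ge0$, which is also the weak limit of $\ph$. We have $\Phi\in L^4(\R^4)$. Moreover $\Phi\neq0$: the lower bound on the local $L^2$ norm of $\ph$ and $\|\ph\|_4=1$ give a lower bound on its local $L^1$ norm. We pass to the limit in
$$
\langle f,\ph\rangle=\langle Gf,(\nu m^{-2}-h)\ph\rangle
$$
and find $\Phi=\Gamma*((\vartheta-h_0)\Phi)$, where $\vartheta=\lim\nu\,\E u^2/m^2$. By \eqref{e2.5}, $\vartheta\le1$. Hence
$$
-\Delta\Phi+(1-\vartheta)\Phi=-h_0\Phi\in L^{4/3},
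$$
so that $\nabla\Phi\in L^2$ and $S\|\Phi\|_4^2\le\|\nabla\Phi\|_2^2\le\|(h_0)_-\|_2\|\Phi\|_4^2$. This is a contradiction.
\hfill$\square$
\medskip

We next describe the shape of a defect. Its {\it radius} $r_\ph$ is the smallest radius of a ball $B(x_\ph,r_\ph)$ which carries three quarters of the mass $\int\ph^4$. For a cutoff function $\chi$ we have
$$
\langle\chi\ph,H\chi\ph\rangle=s\int\chi^2\ph^4+\int|\nabla\chi|^2\ph^2 .
$$
If the support of $\chi$ carries a mass at most $3/4$, then \eqref{e2.3} and H\"older's inequality give
\begin{equation}\label{e4.5}
s\|\chi\ph\|_4^2\le\langle\chi\ph,H\chi\ph\rangle\le8\int|\nabla\chi|^2\ph^2 .
\end{equation}
Suppose that $r_\ph\le1/10$. We cover $B(x_\ph,r_\ph)$ by boundedly many balls of radius $r_\ph/4$ and apply \eqref{e4.5} to the heaviest one. This gives $\int_{B(x_\ph,2r_\ph)}\ph^2\ge c\,r_\ph^2$. We {\it attach} $\ph$ to the pair $(r,x_0)$, where $r$ is the dyadic number in $[r_\ph,2r_\ph)$ and $x_0$ is a point of $r\Z^4$ closest to $x_\ph$. For a suitable $c_0$, the event $\cB(r,x_0)$ then occurs.

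\begin{Lemma}\label{l4.2}
On an overwhelming event $\cE$, the following properties hold.

\noindent (i) The Green function of $H$ on $\T^4$ is at most $\eps^{-o(1)}\min(|x-y|,r_*)^{-2}$.

\noindent (ii) Every defect has $r_\ph\ge c\,\eps$. If $r_\ph\le\min(Lr_*,1/10)$, then
$$
\ph(x)\le\eps^{-o(1)}\frac{r_\ph}{(r_\ph+\min(|x-x_\ph|,r_*))^2}.
$$
(iii) Every ball $B$ of radius $r\in[c\,\eps,\min(cLr_*,1)]$ satisfies $\int_BW_0\le c\,r^2$. In particular, for $r\le 2Lr_*$, the sum of the $\kappa_\ph$ over the defects attached to a given pair $(r,x_0)$ is bounded.
\end{Lemma}
{\bf Proof:}
We take $\nu=\nu_*$ and include in $\cE$ the bound $\|V\|_\infty\le c\,\eps^{-2}$. By Lemma \ref{l2.4}, with overwhelming probability $u$ and $1/u$ are at most $\eps^{-o(1)}$ on a grid of mesh $\eps^2$. Harnack's inequality for $-\Delta w+(V+\nu-1/w)w=0$ extends this to the torus.

Let $h\ge0$ satisfy $\|h\|_2\le\frac9{10}s$ and $\|h\|_4\le c/\eps$, and let $w_h=(H-h+\nu_*)^{-1}1$. Lemma \ref{l2.3} gives $|\ln w_h-\ln w|\le c|\ln\eps|^{1/2}$. Hence $\sup w_h/\inf w_h\le\eps^{-o(1)}$. If $F\ge0$ solves $(H-h)F=0$ in a ball of radius at most $r_*$, then $F/w_h$ satisfies the assumption of \eqref{e2.7} with $a=w_h^2$. So $F$ is bounded at the center by $\eps^{-o(1)}$ times its mean. Since $(H-h)^{-1}$ is bounded from $L^{4/3}$ to $L^4$, we deduce as in Lemma \ref{l2.4} that
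\begin{equation}\label{e4.6}
(H-h)^{-1}(x,y)\le\eps^{-o(1)}\min(|x-y|,r_*)^{-2}.
\end{equation}
With $h=0$ this is (i).

Multiplying the equation of a defect by $\ph^3$, we get $\frac34\|\nabla(\ph^2)\|_2^2\le\|V\|_\infty+s\|\ph^2\|_4^2$. As $s$ is small, $\|\ph^2\|_4\le c/\eps$, and H\"older's inequality gives $r_\ph\ge c\,\eps$. For any $x$, the choice $h=s\ph^21_{B(x,r_\ph/2)}$ is allowed, and $(H-h)\ph=0$ in this ball. Therefore $\ph(x)\le\eps^{-o(1)}/r_\ph$. We may also choose $h=s\ph^21_{B^c}$ with $B=B(x_\ph,r_\ph)$. Then $\ph=(H-h)^{-1}(s\ph^31_B)$ and $\int_B\ph^3\le c\,r_\ph$, so that \eqref{e4.6} gives the bound for $|x-x_\ph|\ge2r_\ph$. This proves (ii).

The quantity $r^{-2}\int_{B'}W$, where $B'$ is a fixed multiple of $B$, is $c\lambda$-Lipschitz in $\xi$ and has a bounded mean by \eqref{e2.6}. By concentration it is bounded for all these balls, with overwhelming probability. Since $W_0\ge0$ and $r\ge c\,\eps$, it controls $r^{-2}\int_BW_0$. The last claim follows from the lower bound in the definition of $\cB(r,x_0)$.
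\hfill$\square$
\medskip

We can now close the estimates.

\begin{Proposition}\label{p4.3}
The number $\nu_*$ is bounded as $\eps\to0$. Consequently $\E W\le c\,\eps^\gamma$.
\end{Proposition}
{\bf Proof:}
Assume that $\nu_*\to\infty$ along a sequence, and take $\nu=\nu_*$. For a ball $B$ of radius $Lr_*$, let $E_B$ be the lowest Dirichlet eigenvalue of $H$ in $B$. We say that $B$ is bad if $E_B<\nu_*$, and first prove that
\begin{equation}\label{e4.7}
\P(B\mbox{ is bad})\le\eps^{s^2/(10g^2)}.
\end{equation}
The positive function $Gu$ satisfies $(H+\nu_*)Gu=u$. Therefore $H+\nu_*\ge u/Gu$ in the sense of forms. By \eqref{e3.1}, $Gu/u=(\E u^2+o(1))/m^2$ in probability at each point, and this is at most $(1+o(1))/(4\nu_*)$ by the choice of $M$. Hence $H\ge2\nu_*-3\nu_*1_{\mathcal N}$ for a set $\mathcal N$ such that $|\mathcal N\cap B|=o(r_*^4)$ in probability. By H\"older's inequality and \eqref{e2.3}, $E_B\ge(2-o(1))\nu_*$ in probability. On the other hand, \eqref{e2.3} shows that the normalized Dirichlet ground state satisfies $\|\ph\|_4^2\le E_B/s$. So $\min(E_B,2\nu_*)$ is $(2\lambda\nu_*/s)$-Lipschitz in $\xi$, and \eqref{e4.7} follows by concentration.

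Take a partition of unity $\sum\chi_j^2=1$, subordinate to balls $B_j$ of radius $Lr_*$ with bounded overlap, such that $\sum|\nabla\chi_j|^2\le cL^{-2}\nu_*$ with an absolute constant. Let $\ph$ be a defect. If $B_j$ is not bad and carries a mass at most $3/4$, then \eqref{e4.5} gives $\nu_*\int\chi_j^2\ph^2\le8\int|\nabla\chi_j|^2\ph^2$. A ball with a larger mass exists only if $r_\ph\le Lr_*$, and it then lies in $B(x_\ph,3Lr_*)$. We sum over $j$ and fix $L$ large enough to absorb the gradient terms. Calling $\mathcal A$ the union of the bad balls $B_j$, we obtain on $\cE$, by Lemma \ref{l4.2}(ii):
$$
\int\ph^2\le\eps^{-o(1)}r_\ph^2\,1_{r_\ph\le Lr_*}+2\int_{\mathcal A}\ph^2 .
$$
We multiply by $\kappa_\ph$, sum, and use Lemma \ref{l4.2}(iii). On $\cE$ this gives
$$
\int W=\int W_0\le\eps^{-o(1)}\sum_{(r,x_0)}r^21_{\cB(r,x_0)}+c\,r_*^2\,\#\{j: B_j\mbox{ is bad}\},
$$
where $r$ is dyadic, $c\,\eps\le r\le2Lr_*$, and $x_0$ takes $r^{-4}$ values. The complement of $\cE$ contributes less than $\eps$ to the expectation. By Proposition \ref{p4.1} and \eqref{e4.7},
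$$
\E W\le\eps^{\beta'-o(1)}+c\,\eps^{s^2/(10g^2)}\nu_*+\eps .
$$
Since $\gamma<1$ for $s$ small, this contradicts \eqref{e2.6}.
\hfill$\square$

\section{The original equation}\label{s5}

We fix a constant $\nu$ larger than $\nu_*$ for all small $\eps$. The corresponding $m$ is bounded above and below, and $\sigma\to\bar\sigma$. We write $u=u_\eps$ and define
$$
c_\eps=\mu+\nu-\frac{m^2}\Theta,\qquad H_\eps=-\Delta+\lambda\xi_\eps+c_\eps,\qquad \tilde H_\eps=H_\eps+W .
$$
Thus $G=(\tilde H_\eps+m^2/\Theta)^{-1}$. The expectation of the equation for $u$ gives $\mu\le m^2+\E|\lambda\xi_\eps u|$, so that $c_\eps=O(\lambda\eps^{-2})$.

For $z\in\C\setminus[0,\infty)$, let $\tilde G(z)=(\tilde H_\eps-z)^{-1}$. We also set $\bar G_\eps(z)=\E\tilde G(z')$, where $z'=z$ if $z\notin\R$ and $z'=z+i\lambda^2$ otherwise. By stationarity, $\bar G_\eps(z)$ is a Fourier multiplier. In this section the bracket $\langle f,f'\rangle=\int ff'$ is bilinear.

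\begin{Proposition}\label{p5.1}
In probability, $\tilde G(z)-uG_0(z)u\to0$ in the norm of operators from $L^2$ to $L^4$, and each eigenvalue of $\tilde H_\eps$ tends to the eigenvalue of $-\Delta/\Theta$ with the same index. The symbol of $\bar G_\eps(z)$ converges pointwise to that of $G_0(z)$. For smooth $f,f'$, and with $\eta$ a real white noise,
\begin{equation}\label{e5.1}
\frac1\lambda\big\langle f,(\tilde G(z)-\bar G_\eps(z))f'\big\rangle\to-\frac1{\sqrt{1-\bar\sigma}}\int\eta\;G_0(z)f\;G_0(z)f'
\end{equation}
in law, jointly for finitely many $(f,f',z)$.
\end{Proposition}
{\bf Proof:}
Let $T=(m^2-\Delta)^{-1}$ and $\mathcal R=G-uTu$ on the torus. By Lemma \ref{l3.1} and Proposition \ref{p3.3}, the function $\kappa(y)=[\mathcal R(0,y)]_8$ tends to $0$ in $L^{8/5}$. The square of the norm of $\mathcal R$ from $L^2$ to $L^4$ is at most the $L^4$ norm of the kernel of $\mathcal R^2$. Its expectation is thus bounded by $\|\kappa*\kappa\|_4\to0$.

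By Lemma \ref{l3.1}(i) and compactness, $T^{1/2}(u^2-\Theta)T^{1/2}\to0$ in operator norm, in probability. Therefore the eigenvalues of $G$ are asymptotic to those of $\Theta T$, and $G^n-\Theta^{n-1}uT^nu\to0$ for every $n\ge1$. We apply this to polynomial approximations of $t\mapsto t/(1-(z+m^2/\Theta)t)$ and get $\tilde G(z)-uG_0(z)u\to0$ on $L^2$. The resolvent identity gives the convergence from $L^2$ to $L^4$. In particular, for smooth $f$,
\begin{equation}\label{e5.2}
\|\tilde G(z)f-uG_0(z)f\|_4\to0 .
\end{equation}

If $z$ is real, the argument used for \eqref{e4.7} shows that the spectrum of $\tilde H_\eps$ lies above $z/2$ except with probability $\eps^c$. So in all cases $\|\tilde G(z')\|$ has bounded moments, and $\tilde G(z')-\tilde G(z)=O(\lambda^2)$ in probability. We may replace $z$ by $z'$, and the convergence of the symbol follows from \eqref{e5.2}. We write $\tilde G(z')$ as a combination of $G,\dots,G^4$ and $G^2\tilde G(z')G^2$. This shows that its kernel satisfies the bound of Lemma \ref{l2.4}.

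Let $X$ be the real part of a linear combination of the left hand sides of \eqref{e5.1}. Then $DX=-\Pi'\bar j$, where $j$ is the same combination of the products $\tilde Gf\,\tilde Gf'$. Let $j_0$ be the combination of the $G_0f\,G_0f'$. Lemma \ref{l2.5} applies to $j$ restricted to a period. By \eqref{e5.2}, Lemma \ref{l3.1} and Proposition \ref{p3.3},
$$
\int_0^1\langle DX(\xi),DX(\xi_\tau)\rangle\,d\tau=\cC(1)\|j_0\|_2^2+o(1)\to\varsigma^2:=\frac{\|j_0\|_2^2}{1-\bar\sigma}
$$
in mean. By \eqref{e2.2}, the characteristic function of $X$ satisfies $\phi'(t)=-t\varsigma^2\phi(t)+o(1)$, locally uniformly in $t$. Hence $X$ converges to a centered Gaussian variable with variance $\varsigma^2$.
\hfill$\square$
\medskip

It remains to remove $W$. For $g>2\pi/\sqrt3$ it is not a small perturbation, and we have to exclude resonances between the defects and the energy $z$.

We set $r_1=\eps^{\gamma/8}$ and split $W=W^{small}+W^{big}$, according to whether $r_\ph\le r_1$ or not. If $r_\ph>r_1$, we sum \eqref{e4.5} over a partition of unity at scale $r_1$ and get $\|\ph\|_2^2\ge c\,r_1^2$. As $\|\ph^2\|_2=1$, Proposition \ref{p4.3} shows that, with probability tending to $1$,
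\begin{equation}\label{e5.3}
\int W\le\eps^{7\gamma/8},\qquad\|W^{big}\|_2\le c\,r_1^{-2}\int W\le\eps^{\gamma/2}.
\end{equation}

\begin{Proposition}\label{p5.2}
There is a copy $\xi^\circ$ of $\xi$ with $|\xi-\xi^\circ|\to0$ in probability and the following property. Let $G^\circ$ be the operator $\tilde G(z)$ built from $\xi^\circ$. If $f,f'$ are functions of $\xi^\circ$ which are bounded in $L^4$ in probability, then
$$
\big\langle f,\big((H_\eps-z)^{-1}-G^\circ\big)f'\big\rangle=O(\lambda^2)\quad\mbox{in probability}.
$$
\end{Proposition}
{\bf Proof:}
Write $\xi=\sqrt{1-\lambda^2}\,\xi'+\lambda\xi''$ with independent copies. We first locate the defects by means of $\xi'$ alone. For a pair $(r,x_0)$ with $c\,\eps\le r\le2r_1$, let $d=\mathrm{dist}(\xi,\cB(r,x_0))$. We say that the pair is marked if $\E(d|\xi')\le s/(2\lambda)$. By Markov's inequality and Proposition \ref{p4.1},
$$
\P\big((r,x_0)\mbox{ is marked}\big)\le2\eps^{\beta'}r^{8/3}.
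$$
Given $\xi'$, the function $d$ is $\lambda$-Lipschitz in $\xi''$. So $\cB(r,x_0)$ has conditional probability at most $\exp(-s^2/(8\lambda^4))$ for an unmarked pair. By Lemma \ref{l4.2}, with probability tending to $1$:
\begin{equation}\label{e5.4}
W^{small}\le\eps^{-o(1)}W_1,\qquad W_1(x)=\sum_{(r,x_0)\;marked}\frac{r^2}{(r+|x-x_0|)^4}.
\end{equation}
The part of $W_1$ with a given $r$ is bounded by $c\,r^{-2}|\ln\eps|$, and each of its terms has an integral at most $c\,r^2|\ln\eps|$. Hence
\begin{equation}\label{e5.5}
\E\int W_1^{4/3}\le\eps^{-o(1)}\sum_r r^{-2/3}\,r^{2}\,r^{-4}\,\eps^{\beta'}r^{8/3}\le\eps^{\beta'-o(1)}.
\end{equation}

Let $e=W_1^{2/3}+\eps^{\gamma/4}$. Let $\hat e$ be the unit vector of $\cX$ in the direction of the projection of $e$, and $Z=\lambda^2\rho_\eps*\hat e$. These depend only on $\xi'$. We have $\|Z\|_2\le\lambda^2$. With probability tending to $1$ we also have $\|e\|_2\le1$, and then $Z\ge c\lambda^2e$, because $W_1$ varies by bounded factors at scale $\eps$.

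Let $X=\langle\xi'',\hat e\rangle$, let $X'$ be an independent standard Gaussian variable, and set
$$
\xi^\circ=\xi+\lambda(X'-X)\hat e .
$$
Then $(\xi',\xi^\circ)$ has the law of $(\xi',\xi)$, and $X$ is independent of $(\xi',\xi^\circ,X')$. Denoting with a circle the objects built from $\xi^\circ$, we have
$$
H_\eps=\tilde H_\eps^\circ+U,\qquad U=(X-X')Z-W^\circ .
$$
The bounds \eqref{e5.3} and \eqref{e5.4} hold for $W^\circ$. Together with \eqref{e5.5}, they give $\int(W^\circ)^2/Z\le\eps^{c}$ with probability tending to $1$.

Set $F=G^\circ f$ and $F'=G^\circ f'$. These functions are bounded in $L^4$ in probability. By the resolvent identity and Lemma \ref{l4.2}(i), they are $O(\eps^{-o(1)})$ in $L^\infty$. The quantity to be estimated equals
$$
-\int UFF'+\langle UF,(H_\eps-z)^{-1}UF'\rangle .
$$
The first term is $O(\lambda^2)$. The second is a combination, with coefficients polynomial in $X-X'$, of terms
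$$
\big\langle v,Z^{1/2}(H_\eps-z)^{-1}Z^{1/2}v'\big\rangle,\qquad v\in\{Z^{1/2}F,\;Z^{-1/2}W^\circ F\},
$$
and likewise for $v'$. These vectors do not depend on $X$, and their squared $L^2$ norms are $O(\lambda^2)$ in probability.

We fix everything but $X$ and assume, as we may, that $\mathrm{Im}\,z\ge0$. The operator $H_\eps$ is a self-adjoint operator plus $XZ$. So the function $X\mapsto\langle\bar v,Z^{1/2}(H_\eps-z)^{-1}Z^{1/2}v\rangle$ is holomorphic for $\mathrm{Im}\,X<0$, has a nonnegative imaginary part there, and is bounded by $\|v\|_2^2/|\mathrm{Im}\,X|$. It is therefore the Stieltjes transform of a measure of mass at most $\|v\|_2^2$. By \cite{Loomis}, the set of real $X$ where its modulus exceeds $t$ has measure at most $c\|v\|_2^2/t$. Since $X$ has a bounded density, the result follows by polarization.
\hfill$\square$
\medskip

Our main results follow. The first one concerns the resolvent.

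\begin{Theorem}\label{t5.3}
Let $0<g<\sqrt2\,\pi$. There are deterministic constants $c_\eps=O(\lambda\eps^{-2})$ and, for $z\in\C\setminus[0,\infty)$, deterministic Fourier multipliers $\bar G_\eps(z)$ whose symbols converge pointwise to that of $G_0(z)=(-\Delta-\Theta z)^{-1}$, such that for smooth $f,f'$
$$
\frac1\lambda\big\langle f,\big((H_\eps-z)^{-1}-\bar G_\eps(z)\big)f'\big\rangle\to-\Big(1-\frac{g^2}{2\pi^2}\Big)^{-1/2}\int_{\T^4}\eta\;G_0(z)f\;G_0(z)f' .
$$
Here $\eta$ is a real white noise. The convergence holds in law, jointly for finitely many $(f,f',z)$.
\end{Theorem}
{\bf Proof:}
Apply Proposition \ref{p5.1} to $\xi^\circ$, and then Proposition \ref{p5.2}.
\hfill$\square$

\begin{Theorem}\label{t5.4}
Let $0<g<\sqrt2\,\pi$, let $c_\eps$ be as above and $v_0\in C^\infty(\T^4)$. The solution $\psi_\eps$ of \eqref{e1.1} with $\psi_\eps(0)=u_\eps v_0$ satisfies, for every $T$,
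$$
\sup_{|t|\le T}\big\|\psi_\eps(t)-u_\eps\,e^{it\Delta/\Theta}v_0\big\|_2\to0\quad\mbox{in probability}.
$$
The positive stationary field $u_\eps$ converges weakly to $1$ in probability. At each point, $\ln u_\eps$ converges in law to a Gaussian variable with variance $\ln\Theta$ and mean $-\frac12\ln\Theta$.
\end{Theorem}
{\bf Proof:}
The claims on $u_\eps$ follow from Lemma \ref{l3.1}(i) and from the moments in Proposition \ref{p3.3}. By linearity and since $\|u\|_2$ is bounded in probability, it is enough to consider $v_0=e^{ip\cdot x}$ with $p\in2\pi\Z^4$. Let $f=u^\circ v_0$. By \eqref{e2.8} and $|\xi-\xi^\circ|\to0$, we have $\|f-uv_0\|_2\to0$ in probability. Propositions \ref{p5.1} and \ref{p5.2} give, for $z\notin\R$,
$$
\|f\|_2^2\to\Theta,\qquad\langle\bar f,(H_\eps-z)^{-1}f\rangle\to\frac{\Theta^2}{|p|^2-\Theta z}=\frac\Theta{|p|^2/\Theta-z}.
$$
Thus the spectral measure of $f$ for $H_\eps$ converges to $\Theta\,\delta_{|p|^2/\Theta}$. The result follows from the spectral theorem.
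\hfill$\square$
\medskip

We end with the bottom of the spectrum.

\begin{Theorem}\label{t5.5}
(i) If $g<2\pi/\sqrt3$, then $(H_\eps-z)^{-1}-u_\eps G_0(z)u_\eps\to0$ in operator norm on $L^2$, and each eigenvalue of $H_\eps$ converges to the eigenvalue of $-\Delta/\Theta$ with the same index. Both limits hold in probability.

\noindent (ii) If $g>2\pi/\sqrt3$, then for any constants $c_\eps=o(\eps^{-2})$ the lowest eigenvalue of $H_\eps$ is at most $-c\,\eps^{-2}$, with probability tending to $1$.
\end{Theorem}
{\bf Proof:}
(i) Here $\bar\sigma<2/3$ and $\beta'>4/3$. By Proposition \ref{p4.1}, the expected number of pairs with $c\,\eps\le r\le2r_1$ for which $\cB(r,x_0)$ occurs is at most
$$
\sum_r\eps^{\beta'}r^{-4/3}\le c\,\eps^{\beta'-4/3}\to0 .
$$
So $W=W^{big}$ with probability tending to $1$. By \eqref{e5.3} and \eqref{e2.3}, we then have $0\le W\le c\,\eps^{\gamma/2}H$ in the sense of forms. The conclusions of Proposition \ref{p5.1} pass from $\tilde H_\eps$ to $H_\eps$.

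(ii) Let $\delta>0$ and take $\ph\in C_c^\infty(\R^4)$ with $\|\ph\|_4=1$ and $\|\nabla\ph\|_2^2\le S+\delta$. Set $\ph_j=(\ell\eps)^{-1}\ph((\cdot-x_j)/(\ell\eps))$, where the $x_j$ form a grid of mesh about $\eps^{1-\delta}$. For $\ell$ large, the Gaussian variables $\int\xi_\eps\ph_j^2$ have variance at least $1-\delta$. There are about $\eps^{-4(1-\delta)}$ of them, and their correlations are smaller than any power of $\eps$. By Slepian's lemma, one of them is below $-(1-2\delta)\sqrt{8|\ln\eps|}$ with probability tending to $1$. For this index,
$$
\langle\ph_j,(-\Delta+\lambda\xi_\eps)\ph_j\rangle\le S+\delta-(1-2\delta)\sqrt8\,g .
$$
Since $S/\sqrt8=2\pi/\sqrt3$, the right hand side is a negative constant for $\delta$ small. As $\|\ph_j\|_2^2=c\,\eps^2$, the result follows.
\hfill$\square$

\begin{Remark}
In (ii), a larger constant is of no help. For smooth $f$ we have $\|(-\Delta+\lambda\xi_\eps)f\|_2=O(\lambda\eps^{-2})$ in probability. If $|c_\eps|\ge c\,\eps^{-2}$, the resolvent at a nonreal point thus tends strongly to $0$. So for $g>2\pi/\sqrt3$, no renormalization by a constant gives operators which are uniformly bounded from below and have a nonzero limit.
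\end{Remark}

\end{document}
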